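# ENTROPY OF COCYCLES AND ORBIT EQUIVALENCE RIGIDITY FOR ACTIONS OF HAAGERUP GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a non-amenable group with the Haagerup property, acting freely and ergodically on a probability space with a finite generating partition. We prove that every cocycle with values in a countable group $\Lambda$ is cohomologous to one defined on a factor which carries entropy at most $\beta_1^{(2)}(\Gamma)\log|\Lambda|+\varepsilon$. The bound is sharp. When $\beta_1^{(2)}(\Gamma)=0$ it reduces to $\varepsilon$, for every $\Lambda$, with no malleability or integrability assumption. We deduce that entropy is an orbit equivalence invariant for actions of such groups. For lattices in $SO(n,1)$, $n\ge 3$, it is even an invariant of the group measure space II$_1$ factor.

## 0. Introduction

Orbit equivalence (OE) tends to destroy entropy. All free ergodic actions of infinite amenable groups are OE ([Dy], [OW]), and so are all non-trivial Bernoulli actions of a given free group ([B2]). The opposite behavior occurs in the presence of superrigidity. Popa proved in [P1] that every cocycle for a Bernoulli action of a w-rigid group, with values in a countable group, is cohomologous to a group morphism. Bowen deduced that for sofic ICC groups of this kind, OE Bernoulli actions have the same base entropy ([B1]).

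Popa asked which groups satisfy such a theorem (6.7 in [P1]; see also Problem IV in [I]). The known ones include non-amenable products of infinite groups ([P2]), groups with $L^2$-rigid von Neumann algebra ([PS]) and non-amenable inner amenable groups ([T]). The first $\ell^2$-Betti number $b_1=\beta_1^{(2)}(\Gamma)$ has long been expected to govern the answer. Peterson and Sinclair showed that $b_1=0$ is necessary if circle valued cocycles are allowed ([PS]). All these superrigidity results use a deformation of the action. Zimmer's theorem ([Z]) applies to general actions, but needs algebraic targets.

This paper treats general actions and general countable targets together. Cocycles cannot be untwisted in this generality, even for Kazhdan groups ([P3]). But one can ask how much of the randomness of the action a cocycle needs. We show that for groups with the Haagerup property this amount is measured exactly by $b_1$.

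To state the results we need a notion of entropy. Let $\Gamma\curvearrowright^\sigma(X,\mu)$ have a finite generating partition $\alpha$, with translates $\alpha_g$, and let $\mathcal F$ be a factor. Put
$$h(\sigma\mid\mathcal F)=\inf_{\ell}\ \mathbb E\, H\Big(\alpha_e\ \Big|\ \mathcal F\vee\bigvee_{\ell_g<\ell_e}\alpha_g\Big),$$
where $\ell$ runs over the stationary real valued random fields on $\Gamma$ that are independent of $X$. We write $h(\sigma)$ when $\mathcal F$ is trivial. For amenable groups this is the Kolmogorov–Sinai entropy, by Kieffer's formula ([Ki], [AMR]). For Haagerup groups it still does not depend on $\alpha$ (see 3.1). It is the base entropy for a Bernoulli action. It is positive whenever $\alpha_e$ is not determined by the other $\alpha_g$, as for Gibbs measures of bounded finite range interactions.

We say that a cocycle $w$ *descends* to $\mathcal F$ if it is cohomologous to an $\mathcal F$-measurable cocycle. The *entropy of $w$* is
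$$h(w)=\inf\{h(\sigma)-h(\sigma\mid\mathcal F)\ :\ w\text{ descends to }\mathcal F\}.$$
Popa's theorem says that cocycles descend to the trivial factor. Thus $h(w)=0$ is a weaker form of his conclusion, which makes sense for general actions.

**0.1. Theorem (Entropy of cocycles).** *Let $\Gamma$ be a non-amenable Haagerup group with $b_1<\infty$, and $\sigma$ a free ergodic $\Gamma$-action with a finite generating partition. Then every cocycle $w$ for $\sigma$ with values in a countable group $\Lambda$ satisfies*
$$h(w)\le b_1\log|\Lambda|,$$
*where $0\cdot\infty=0$. If $\Gamma$ is finitely generated and $\Lambda\ne\{e\}$ is finite, equality holds for the cocycle $w(y,g)=y_e^{-1}y_g$ on the quotient of $\Lambda^\Gamma$ by left multiplication by constants.*

**0.2. Corollary.** *For a finitely generated non-amenable Haagerup group $\Gamma$, we have $\beta_1^{(2)}(\Gamma)=0$ if and only if $h(w)=0$ for all actions $\sigma$, countable groups $\Lambda$ and cocycles $w$ as in 0.1.*

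Non-amenable Haagerup groups with $b_1=0$ include the lattices in $SO(n,1)$, $n\geq3$, and in $SU(n,1)$, $n\ge2$, as well as the groups $\mathbb F_n\times\mathbb F_m$ and $\mathbb F_n\rtimes\mathbb Z$, $2\le n,m<\infty$ (see [CCJJV], [L]).

We denote by $\mathcal R_\theta^t$ the amplification by $t>0$ of the orbit relation of an action $\theta$. The Rokhlin entropy $h^{\rm Rok}(\theta)$ is the infimum of the Shannon entropies of its generating partitions.

**0.3. Theorem (OE invariance of entropy).** *Let $\Gamma,\sigma$ be as in 0.1, with $b_1=0$. Let $\theta$ be a free ergodic action of an arbitrary countable group $\Lambda$, with $\mathcal R_\sigma\simeq\mathcal R_\theta^t$. Then $h^{\rm Rok}(\theta)\ge t\,h(\sigma)$. If $\theta$ has a finite generating partition, then*
$$h(\theta)=t\,h(\sigma).$$

**0.4. Corollary.** *Let $\Gamma\curvearrowright^\sigma X$ and $\Lambda\curvearrowright^\theta Y$ be free ergodic actions with finite generating partitions.*

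*$1^\circ$. If $\Gamma$ is a finitely generated non-amenable Haagerup group and $h(\sigma)>0$, then $\mathcal R_\sigma$ has trivial fundamental group.*

*$2^\circ$. Let $\Gamma$ be a lattice in $SO(n,1)$, $n\ge3$, or in $SU(n,1)$, $n\ge2$, or a product of two finitely generated non-abelian free groups. If $L^\infty X\rtimes\Gamma\simeq(L^\infty Y\rtimes\Lambda)^t$, then $h(\theta)=t\,h(\sigma)$.*

These statements apply, for instance, to the fundamental groups of closed hyperbolic 3-manifolds, all of whose $\ell^2$-Betti numbers vanish.

The closest earlier results are of two kinds. Bowen and Tucker-Drob ([BT]) showed that for groups satisfying Popa's theorem, the weak Pinsker entropy is an OE invariant. This quantity measures the Bernoulli direct factors of an action. Austin ([Au]) and Kerr and Li ([KL]) proved invariance of entropy for orbit equivalences whose cocycles are integrable or have finite Shannon entropy. From them we take the idea of recording a cocycle on a sparse graph. That entropy relative to a factor containing the cocycle is preserved goes back to Rudolph and Weiss ([RW]). For the example in 0.1, see [P3] and [GS].

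The main difficulty is that a general cocycle may have infinite Shannon entropy even on a very sparse connected graph. So we record it only on a sparse graph with infinite components, on which it takes finitely many values. We then bound the entropy of the connections between these components by an $\ell^2$-dimension. To do this, we reveal the variables in the order given by a slowly varying Gaussian field. A connection which is not determined by its past produces a finite cut, and these cuts are linearly independent.

Entropy along random orders has been used for non-amenable groups in [AuP], [S2]. The use of a slowly varying order is inspired by spatial coupling in coding theory ([KRU]). The counting of undetermined edges is modeled on minimal spanning forests ([LPS]).

We do not settle Popa's problem itself. Our cocycles are shown to have zero entropy rather than to untwist, and the Haagerup property is essential to the proof.

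Section 1 collects background. In Section 2 we study slowly varying orders, and in Section 3 we derive the properties of $h$ that we need. Section 4 contains the main estimate. The results above are proved in Section 5.

## 1. Preliminaries

**1.1. Actions and cocycles.** Unless otherwise specified, actions preserve a probability measure on a standard space. A *partition* of $X$ is a measurable map $\alpha$ to a finite set, and $\alpha_g(x)=\alpha(g^{-1}x)$. A *factor* is an invariant $\sigma$-algebra $\mathcal F$. We denote by $X_{\mathcal F}$ the corresponding quotient space, by $\mu_\omega$, $\omega\in X_{\mathcal F}$, the fiber measures, and by $\alpha^\Gamma$ the factor generated by $\alpha$.

As in [P1], a cocycle satisfies $w(x,g)w(g^{-1}x,g')=w(x,gg')$. We encode it by $c_x(a,b)=w(x,a)^{-1}w(x,b)$, $a,b\in\Gamma$. Then
$$c(a,b)c(b,d)=c(a,d),\qquad c_{gx}(ga,gb)=c_x(a,b).$$
In these terms, the cocycles cohomologous to $c$ are those of the form $v_a^{-1}c(a,b)v_b$, with $v:X\to\Lambda$ measurable.

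We use two results on generators of a free ergodic action of an infinite group.

(1.1.1) ([S1]) If the Rokhlin entropy is finite, it is the infimum of $H(\alpha)$ over the finite generating partitions $\alpha$.

(1.1.2) ([ST], [S1]) There are partitions $\gamma$ with $H(\gamma)$ arbitrarily small such that the action on the factor $\gamma^\Gamma$ is free.

**1.2. Density and dimension.** Let $I=\Gamma\times J$, with $J$ finite. We call the points $i_j=(e,j)$ *roots*. Random objects will always be measurable and equivariant over some action $\Gamma\curvearrowright\Omega$. A random set $A\subset I$ has *density* $\operatorname{dens}A=\sum_j\mathbb P(i_j\in A)$. The *mass transport principle* states that
$$\sum_j\mathbb E\sum_k m(i_j,k)=\sum_j\mathbb E\sum_k m(k,i_j)$$
for any random kernel $m$ for which the sums converge absolutely.

A random closed subspace $\mathcal H\subset\ell^2I$, with orthogonal projection $p$, has dimension $\dim\mathcal H=\sum_j\mathbb E\langle p\delta_{i_j},\delta_{i_j}\rangle$. This is the von Neumann dimension over $L^\infty\Omega\rtimes\Gamma$. It is monotone, it satisfies $\dim\ell^2A=\operatorname{dens}A$, and it obeys the rank–nullity formula for bounded equivariant operators (see [L]). By the dimension of a non-closed subspace we mean that of its closure.

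**1.3. The first $\ell^2$-Betti number.** For a finite set $T\subset\Gamma\setminus\{e\}$, let $\mathcal E_T=\Gamma\times T$. We view $(g,s)$ as an edge from $g$ to $gs$. Paths may traverse edges in either direction. For a function $\psi$ on $\Gamma$, put $d\psi(g,s)=\psi(gs)-\psi(g)$.

Let $\mathcal C$ be a finite set of words in $T^{\pm1}$ which are trivial in $\Gamma$. The closed paths labeled by these words are called *cells*. They are indexed by $\Gamma\times\mathcal C$. Let $Z(T,\mathcal C)\subset\ell^2\mathcal E_T$ be the space of cochains with zero sum around every cell.

The Cheeger–Gromov description of $b_1$ by an exhaustion with cofinite complexes ([CG]; see also [L], [G]) gives the following.

(1.3.1) Let $\Gamma$ be infinite. For every finite $T_0$ and $\varepsilon>0$ there are $T\supset T_0$ and $\mathcal C$ such that the restriction of $Z(T,\mathcal C)$ to $\mathcal E_{T_0}$ has dimension at most $1+b_1+\varepsilon$.

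This restriction contains $d(\ell^2\Gamma)$. If $T_0$ generates a non-amenable group, then $d(\ell^2\Gamma)\subset\ell^2\mathcal E_{T_0}$ is closed and has dimension $1$.

If $T$ generates $\Gamma$, the space of $\ell^2$-cochains with zero sum around *all* closed paths has dimension exactly $1+b_1$.

**1.4. Slowly varying Gaussian fields.** From now on $\Gamma$ has the Haagerup property. Thus there are real positive definite functions $\varphi_n\in c_0(\Gamma)$ with $\varphi_n(e)=1$ and $\varphi_n\to1$ pointwise ([CCJJV]).

Let $\zeta^n$ be the stationary centered Gaussian field on $\Gamma$ with covariance $\varphi_n$. Let $(\eta_i)_{i\in I}$ be independent standard Gaussians, independent of $\zeta^n$. For $i=(g,j)\in I$ put
$$\xi^n_i=(1-1/n)^{1/2}\zeta^n_g+n^{-1/2}\eta_i .$$
These fields are always taken independent of all other data. Each $\xi^n_i$ is a standard Gaussian, and $\xi_i^n-\xi_k^n\to0$ in probability for fixed $i,k$.

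For fixed $n$ we drop the superscript, write $q(i,k)=\mathbb E\,\xi_i\xi_k$, and put
$$N_i=\{k\in I: q(i,k)>1/2\}.$$
The sets $N_i$ are finite, and $k\in N_i$ if and only if $i\in N_k$.

## 2. Some generalities on random orders

**2.1. Definition.** A *rank function* on $I=\Gamma\times J$, over an action $\Gamma\curvearrowright\Omega$, is a random increasing submodular function $\rho$ on the finite subsets of $I$, with $\rho(\emptyset)=0$ and $\rho(\{i\})\le K$ for some constant $K$. For any $A\subset I$ put
$$\rho(i\mid A)=\inf\{\rho(A_0\cup\{i\})-\rho(A_0): A_0\subset A\text{ finite}\}.$$
This lies in $[0,K]$, decreases as $A$ grows, and is continuous along increasing unions. The quantity
$$M(i,k\mid A)=\rho(i\mid A)-\rho(i\mid A\cup\{k\})$$
is symmetric in $i$ and $k$. This is clear for finite $A$, and follows in general by continuity.

A *labeling* is a random function $\ell:I\to\mathbb R$, defined over any extension of $\Omega$. The *past* of $i$ is $P_i(\ell)=\{k:\ell_k<\ell_i\}$. We put
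$$\Phi(\rho,\ell)=\sum_j\mathbb E\,\rho\big(i_j\mid P_{i_j}(\ell)\big),\qquad h(\rho)=\inf_\ell\Phi(\rho,\ell).$$

Our first lemma says that all the distant labels can be moved at once, at a cost independent of $n$.

**2.2. Lemma.** *Fix $n$ and $i$, and let $D=(\xi_k-\xi_i)_{k\in I}$. Let $\psi:\mathbb R^I\to[0,K]$ be Borel and non-decreasing for the coordinatewise order. If $p\in\mathbb R^I$ vanishes on $N_i$, then*
$$|\mathbb E\,\psi(D+p)-\mathbb E\,\psi(D)|\le K\|p\|_\infty .$$

*Proof.* Let $u=\|p\|_\infty$ and $\xi'=\xi+2u\,q(i,\cdot)$. The field $\xi$ is the sum of $q(i,\cdot)\xi_i$ and a field independent of $\xi_i$. Hence the total variation distance between the laws of $\xi$ and $\xi'$ is at most that between $N(0,1)$ and $N(2u,1)$, which is at most $u$.

The differences for $\xi'$ are $D'_k=D_k-2u(1-q(i,k))$. Thus $D'_k\le D_k$ for all $k$, and $D'_k\le D_k-u$ for $k\notin N_i$. So $D'\le D+p$, and
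$$\mathbb E\,\psi(D+p)\ge\mathbb E\,\psi(D')\ge\mathbb E\,\psi(D)-Ku.$$
For the opposite inequality, apply this to $\psi(\cdot+p)$ and $-p$. $\square$

**2.3. Proposition.** *For every $n$ and every bounded labeling $a$,*
$$|\Phi(\rho,\xi^n+a)-\Phi(\rho,\xi^n)|\le2|J|K\|a\|_\infty .$$

*Proof.* Put $u=\|a\|_\infty$ and $\ell^r=\xi+ra$, $0\le r\le1$. It is enough to show that
$$|\Phi(\rho,\ell^{r+\delta})-\Phi(\rho,\ell^r)|\le2|J|Ku\delta+O(\delta^2),\tag{2.3.1}$$
uniformly in $r$. The implied constant may depend on $n$ and $u$.

Let $P_i'$ be the set which agrees with $P_i(\ell^{r+\delta})$ on $N_i$ and with $P_i(\ell^r)$ off $N_i$. Differences of labels change by at most $2u\delta$. So Lemma 2.2, applied conditionally on $(\rho,a)$, gives
$$|\mathbb E\,\rho(i\mid P_i(\ell^{r+\delta}))-\mathbb E\,\rho(i\mid P'_i)|\le2Ku\delta .\tag{2.3.2}$$

For $k\in N_i\setminus\{i\}$, let $\epsilon_{ik}$ be $1$ if $k$ leaves the past of $i$ between times $r$ and $r+\delta$, let it be $-1$ if $k$ enters that past, and let it be $0$ otherwise. Ties have probability zero, so $\epsilon_{ki}=-\epsilon_{ik}$.

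If $\epsilon_{ik}\neq0$, then $|\ell^r_i-\ell^r_k|\le2u\delta$. Because of the independent summands $\eta_k$, this has probability $O(\delta)$. The probability that it happens for two different $k\in N_i\setminus\{i\}$ is $O(\delta^2)$. Writing $B_{ik}(z)=\{l\ne i,k:\ell^r_l<z\}$, we obtain
$$\mathbb E\,\rho(i\mid P'_i)-\mathbb E\,\rho(i\mid P_i(\ell^r))=\sum_{k\in N_i\setminus\{i\}}\mathbb E\big[\epsilon_{ik}M(i,k\mid B_{ik}(\ell_i^r))\big]+O(\delta^2).\tag{2.3.3}$$

We claim that on the right, $\ell_i^r$ can be replaced by $m_{ik}=(\ell_i^r+\ell_k^r)/2$, with an error $O(\delta^2)$. Condition on $\rho$, $a$, $\zeta$, on the $\eta_l$ with $l\ne i,k$, and on $\eta_i-\eta_k$. This determines $\epsilon_{ik}$, the sets $B_{ik}(z)$, and the number $\tau=\ell^r_i-m_{ik}$. We have $|\tau|\le u\delta$ when $\epsilon_{ik}\neq0$.

The variable $m_{ik}$ is conditionally Gaussian with variance $1/(2n)$, so it has a bounded density. The function $z\mapsto M(i,k\mid B_{ik}(z))$ is a difference of two monotone functions with values in $[0,K]$. Translating it by $\tau$ therefore changes it by at most $2K|\tau|$ in $L^1(\mathbb R)$. Thus the conditional error is $O(\delta)$, and it occurs on an event of probability $O(\delta)$. This proves the claim.

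The kernel $\epsilon_{ik}M(i,k\mid B_{ik}(m_{ik}))$ is antisymmetric. By mass transport, the sum of (2.3.3) over the roots $i$ is $O(\delta^2)$. Together with (2.3.2), this gives (2.3.1). $\square$

**2.4. Corollary.** *$1^\circ$. For every labeling $a$ and every $i$,*
$$\limsup_n\mathbb E\,\rho(i\mid P_i(\xi^n+a))\le\mathbb E\,\rho(i\mid P_i(a)).$$

*$2^\circ$. We have $h(\rho)=\lim_n\Phi(\rho,\xi^n)=\inf_n\Phi(\rho,\xi^n)$.*

*Proof.* For finite $A\subset I$, the set $P_i(\xi^n+a)$ contains $P_i(a)\cap A$ with probability tending to $1$. Letting $A$ increase to $I$ gives $1^\circ$.

Let $\ell$ be any labeling. After composing with an increasing function, we may assume that $0<\ell<1$. For $u>0$, part $1^\circ$ and 2.3, applied to $a=u\ell$, give
$$\limsup_n\Phi(\rho,\xi^n)\le\Phi(\rho,\ell)+2|J|Ku.$$
Let $u\to0$ and take the infimum over $\ell$. Since $\Phi(\rho,\xi^n)\geq h(\rho)$ for every $n$, this proves $2^\circ$. $\square$

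## 3. Entropy along random orders

Let $Z=(Z^j)_{j\in J}$ be a finite family of partitions of $X$, and let $\mathcal F$ be a factor. Write $Z_{(g,j)}=Z^j_g$ and $Z_A=(Z_i)_{i\in A}$. Then
$$\rho_{Z|\mathcal F}(A)=H_{\mu_\omega}(Z_A),\qquad\omega\in X_{\mathcal F},$$
is a rank function over $X_{\mathcal F}$. We put $h(Z\mid\mathcal F)=h(\rho_{Z|\mathcal F})$.

The labelings in this definition may depend on $\omega$. By 2.4, however,
$$h(Z\mid\mathcal F)=\inf_n\sum_j\mathbb E\,H\big(Z_{i_j}\mid Z_{P_{i_j}(\xi^n)}\vee\mathcal F\big).\tag{3.0.1}$$
So for a single partition we recover the definition in the introduction.

**3.1. Proposition.** *The number $h(Z\mid\mathcal F)$ depends only on $\mathcal F$ and on the factor $Z^\Gamma\vee\mathcal F$.*

*Proof.* It suffices to show that $h(Z,\beta\mid\mathcal F)=h(Z\mid\mathcal F)$ when the partition $\beta$ is $Z^\Gamma\vee\mathcal F$-measurable. Placing all the $\beta_g$ after all the $Z_i$ gives the inequality $\le$.

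For the converse we first reduce to a local $\beta$. Replacing $\beta$ by $\beta'$ changes the rank of a finite set $A$ by at most $|A|(H(\beta|\beta')+H(\beta'|\beta))$ in $L^1$. Also, $h(Z,\beta\mid\mathcal F)$ is an infimum, over labelings and finite windows, of expressions involving only the ranks of subsets of the window. It is therefore upper semicontinuous in $\beta$. So we may assume that $\beta$ is $Z_A\vee\mathcal F$-measurable for some finite $A\subset\Gamma\times J$.

Write $(g,*)$ for the index of $\beta_g$. Let $a$ be $0$ on $\Gamma\times J$ and $u>0$ on $\Gamma\times\{*\}$. Let $L$ be the set of $k\in\Gamma\times J$ for which there is $g$ with $k\in gA$ and $\xi_k\ge\xi_{(g,*)}+u$. Then $\operatorname{dens}L\to0$ as $n\to\infty$. Define a labeling $\ell'$ of $\Gamma\times J$ to be $-2$ on $L$ and $\arctan\xi$ elsewhere.

Let $i\in(\Gamma\times J)\setminus L$. If $(g,*)\in P_i(\xi+a)$, then each $k\in gA$ lies in $L$ or satisfies $\xi_k<\xi_i$. Thus, on almost every fiber, all variables indexed by $P_i(\xi+a)$ are functions of $Z_{P_i(\ell')}$. It follows that
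$$h(Z\mid\mathcal F)\le\Phi(\rho_{Z|\mathcal F},\ell')\le\Phi(\rho_{Z,\beta|\mathcal F},\xi+a)+K\operatorname{dens}L .$$
By 2.3 and 2.4, the upper limit of the right side as $n\to\infty$ is at most $h(Z,\beta\mid\mathcal F)+2(|J|+1)Ku$. Now let $u\to0$. $\square$

Thus $h(\sigma\mid\mathcal F)=h(Z\mid\mathcal F)$ for any family $Z$ which generates $X$ together with $\mathcal F$.

**3.2. Lemma.** *Let $\alpha$ be a finite generating partition for $\sigma$.*

*$1^\circ$. We have $H(\alpha_e\mid\alpha_g,\ g\ne e)\le h(\sigma)\le H(\alpha)$.*

*$2^\circ$. The number $h(\sigma\mid\mathcal F)$ decreases as $\mathcal F$ grows. If $\mathcal F_m$ increases to $\mathcal F$, then $h(\sigma\mid\mathcal F_m)\to h(\sigma\mid\mathcal F)$.*

*$3^\circ$. For every partition $\beta$, we have $h(\sigma\mid\mathcal F)\le h(\sigma\mid\mathcal F\vee\beta^\Gamma)+H(\beta)$.*

*Proof.* Part $1^\circ$ is clear. Part $2^\circ$ follows from (3.0.1) and martingale convergence, by exchanging two infima. For $3^\circ$, use the family $(\alpha,\beta)$. Give all the $\beta_g$ the same lowest label, and order the $\alpha_g$ by $\xi^n$. $\square$

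## 4. Finite cuts and the use of the $\ell^2$-Betti number

In this section $\Gamma$ is non-amenable with $b_1<\infty$. The action $\sigma$ is free and has a finite generating partition $\alpha$, and $c$ is a cocycle with values in a countable group $\Lambda$. For an edge $f=(g,s)$ we write $c(f)=c(g,gs)$.

**4.1. Lemma.** *Let $\varepsilon>0$. There are a finite set $S$, a random set $E_0\subset\mathcal E_S$ over $X$, and a partition $\gamma_0$ with $H(\gamma_0)<\varepsilon$, such that:*

*(a) $E_0$ has positive density, and each of its edges lies in an infinite component of $E_0$;*

*(b) $E_0$ and the values of $c$ on $E_0$ are $\gamma_0^\Gamma$-measurable.*

*Proof.* By non-amenability there are a finite symmetric set $S$ and $\kappa>0$ such that at least $\kappa|A|$ edges of $\mathcal E_S$ leave each finite set $A\subset\Gamma$. By mass transport, any random partition of $\Gamma$ into finite sets cuts a set of edges of density at least $\kappa$.

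Choose a finite set $\Lambda_0\subset\Lambda$ such that the complement of $G=\{f\in\mathcal E_S:c(f)\in\Lambda_0\}$ has density less than $\kappa/2$. By freeness, $G$ is a locally finite measure preserving graph on $X$.

Suppose that almost all its components were finite or two-ended. Then its connectivity relation would be hyperfinite ([A]). A finite subrelation would cut a subset of $G$ of density less than $\kappa/2$, contradicting the first paragraph. So, on a set of positive measure, the components of $G$ are infinite and not two-ended.

A locally finite measure preserving graph with such components has a measurable spanning subforest whose trees are one-ended ([CGMT]). Removing an edge of this forest separates a finite set from its tree. Let $E^{(k)}\subset G$ consist of the forest edges for which this set has at least $k$ vertices. Then $E^{(k)}$ satisfies (a), since with any edge it contains the ray from that edge to the end. Also $\operatorname{dens}E^{(k)}\to0$.

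Let $\gamma_0$ record, for each $s\in S$, the value $c(e,s)$ if $(e,s)\in E^{(k)}$, and a blank symbol otherwise. Its range is a fixed finite set, and it is entirely blank with probability tending to $1$. So $E_0=E^{(k)}$ works for large $k$. $\square$

The next result is the main estimate. It will be important that its bound involves only the values of $c$ on $E$, although the proof uses $c$ on many other edges.

**4.2. Proposition.** *Let $\mathcal F$ be a factor, $T_0$ a finite set, and $E_0,E\subset\mathcal E_{T_0}$ two $\mathcal F$-measurable random sets. Assume that:*

*(a) the values of $c$ on $E_0$ are $\mathcal F$-measurable;*

*(b) every endpoint of an edge of $E$ lies in an infinite component of $E_0$;*

*(c) the values of $c$ on $E$ lie in a finite non-empty set $\Lambda_0$.*

*Let $\mathcal F'$ be generated by $\mathcal F$ and the values of $c$ on $E$. Then*
$$h(\sigma\mid\mathcal F)-h(\sigma\mid\mathcal F')\le b_1\log|\Lambda_0| .$$

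*Proof.* Fix $\varepsilon>0$. Enlarge $T_0$ so that it generates a non-amenable group, and choose $T,\mathcal C$ as in (1.3.1).

*Step 1: a dimension bound.* We claim that
$$\dim\{z|_E:\ z\in Z(T,\mathcal C),\ z|_{E_0}=0\}\le b_1+\varepsilon .\tag{4.2.1}$$
Let $\mathcal H_0$ be the closure of the restriction of $Z(T,\mathcal C)$ to $\mathcal E_{T_0}$. Let $\mathcal H\subset\mathcal H_0$ consist of the cochains vanishing on $E_0$. The subspace $d(\ell^2\Gamma)$ has codimension at most $b_1+\varepsilon$ in $\mathcal H_0$. So $\mathcal H\cap d(\ell^2\Gamma)$ has codimension at most $b_1+\varepsilon$ in $\mathcal H$.

If $\psi\in\ell^2\Gamma$ and $d\psi$ vanishes on $E_0$, then $\psi$ vanishes on each infinite component of $E_0$. By (b), $d\psi$ vanishes on $E$. This proves (4.2.1).

*Step 2: a local approximation of $c$.* Let $L$ be the total length of the words in $\mathcal C$. Since $\alpha$ generates, we can choose a finite non-empty set $V\subset\Gamma$ and, for each $s\in T$, a function of $(\alpha_v)_{v\in V}$ which equals $c(e,s)$ with probability close to $1$. Translating these functions, we get for each edge $f=(g,s)\in\mathcal E_T$ a function $c'(f)$ of $(\alpha_v)_{v\in gV}$.

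Let $B=\{f:c(f)\ne c'(f)\}$. We choose the approximation so that $(1+L)\operatorname{dens}B<\varepsilon$, and so that the partition recording which root edges lie in $B$ has entropy less than $\varepsilon$.

Adjoin this partition to both $\mathcal F$ and $\mathcal F'$. By 3.2, this lowers $h(\sigma\mid\mathcal F)-h(\sigma\mid\mathcal F')$ by at most $\varepsilon$. So we may assume that $B$ is $\mathcal F$-measurable.

*Step 3: the order.* Let $I=\Gamma\sqcup\mathcal E_T$. Put $Z_v=\alpha_v$ for $v\in\Gamma$. For an edge $f$, put $Z_f=c(f)$ if $f\in E$, and let $Z_f$ be blank otherwise. Let $\rho=\rho_{Z|\mathcal F}$.

By (3.0.1) there is a labeling $\ell'$ of $\Gamma$, independent of $X$ and with values in $(0,1)$, such that
$$\Phi(\rho_{\alpha|\mathcal F'},\ell')\le h(\sigma\mid\mathcal F')+\varepsilon.$$
Fix $u>0$. Let $a$ be $0$ on the edges and $u\ell'$ on the vertices. By 3.1, we have $h(\sigma\mid\mathcal F)\le\Phi(\rho,\xi^n+a)$.

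For the labeling $a$, all edges precede all vertices. So by 2.4.$1^\circ$ the term of the root vertex in $\Phi(\rho,\xi^n+a)$ has upper limit at most $h(\sigma\mid\mathcal F')+\varepsilon$. Hence
$$h(\sigma\mid\mathcal F)-h(\sigma\mid\mathcal F')\le\varepsilon+\limsup_n\sum_{f\text{ a root edge}}\mathbb E\,\rho(f\mid P_f(\xi^n+a)).\tag{4.2.2}$$

*Step 4: undetermined edges.* Fix $n$ and $f\in E$, and put $D_k=\xi_k-\xi_f$. Let $G_f$ be the graph consisting of:

- the edges of $E_0$;
- the edges $f'\in E$ with $D_{f'}<0$;
- the edges $(g,s)\notin B$ such that $D_v<-u$ for all $v\in gV$.

On almost every fiber over $\mathcal F$, the values of $c$ on $G_f$ are functions of the variables indexed by $P_f(\xi+a)$. If $G_f$ joins the endpoints of $f$, the cocycle identity therefore gives $\rho(f\mid P_f(\xi+a))=0$. Otherwise this quantity is at most $\log|\Lambda_0|$. For $f\notin E$ it is zero.

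So the sum in (4.2.2) is at most $\operatorname{dens}(U)\log|\Lambda_0|$, where $U$ is the set of $f\in E$ whose endpoints are not joined in $G_f$.

Define $G_f^+\supset G_f$ and $U^+\subset U$ in the same way, after replacing $D_k$ by $D_k-2u$ for all $k\notin N_f$. The indicator that the endpoints of $f$ are not joined is a non-decreasing function of $D$. Lemma 2.2, applied conditionally on $\mathcal F$, gives
$$\operatorname{dens}U\le\operatorname{dens}U^++2u|T| .\tag{4.2.3}$$

*Step 5: finite cuts.* Call $\lfloor\xi_i/u\rfloor$ the *level* of $i\in I$. Call an edge $f'=(g,s)$ *regular* if $f'\notin B$ and all vertices of $gV$ have the same level as $f'$. Call a cell *intact* if all its edges are regular and have the same level.

Let $r_n$ be the density of the irregular edges, and $r_n'$ the density of the cells which are not intact. Finitely many given points of $I$ have the same level with probability tending to $1$. Hence
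$$\limsup_n(r_n+r_n')\le(1+L)\operatorname{dens}B<\varepsilon .\tag{4.2.4}$$

Let $U_1$ be the set of regular edges in $U^+$. For $f\in U_1$, let $C_f$ be the component in $G_f^+$ of the terminal vertex of $f$. Let $z_f$ be the cochain equal to $d1_{C_f}$ on the regular edges having the level of $f$, and to $0$ on all other edges. Then:

- $z_f(f)=1$;
- $z_f$ vanishes on $E_0$, and on every $f'\in E$ with $\xi_{f'}<\xi_f$;
- $z_f$ has zero sum around every intact cell, since on such a cell it equals either $d1_{C_f}$ or $0$.

Moreover, $z_f$ is supported in the finite set
$$Q_f=\{(g,s)\in\mathcal E_T: gV\cap N_f\ne\emptyset\}.$$
Indeed, let $f'=(g,s)\notin Q_f$ be regular and have the level of $f$. Every $v\in gV$ lies outside $N_f$ and satisfies $D_v<u$. Thus $D_v-2u<-u$. So $f'\in G_f^+$, and $d1_{C_f}(f')=0$.

*Step 6: counting the cuts.* Let $\mathcal Z\subset\ell^2\mathcal E_T$ be the space of cochains which vanish on $E_0$ and have zero sum around all intact cells. Those which have zero sum around all cells form a subspace of codimension at most $r_n'$. So (4.2.1) gives
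$$\dim(\mathcal Z|_E)\le b_1+\varepsilon+r'_n .$$

For $\tau>0$, let $U_\tau$ be the set of $f\in U_1$ such that $|\xi_{f'}-\xi_f|\ge\tau$ for all $f'\in Q_f\setminus\{f\}$. The matrix $(z_f(f'))_{f,f'\in U_\tau}$ has entries in $\{0,\pm1\}$, with a bounded number of non-zero entries in each row and column. Its diagonal entries are $1$.

If an off-diagonal entry $z_f(f')$ is non-zero, then $f$ and $f'$ have the same level and $\xi_{f'}\ge\xi_f+\tau$. The off-diagonal part is therefore nilpotent, and the matrix is invertible on $\ell^2U_\tau$.

Since each $z_f$ lies in $\mathcal Z$, the restriction of $\mathcal Z$ to $U_\tau$ is all of $\ell^2U_\tau$. Hence $\operatorname{dens}U_\tau\le\dim(\mathcal Z|_E)$. Letting $\tau\to0$, we get
$$\operatorname{dens}U^+\le\operatorname{dens}U_1+r_n\le b_1+\varepsilon+r_n+r_n'.$$

Combining this with (4.2.2)–(4.2.4) gives
$$h(\sigma\mid\mathcal F)-h(\sigma\mid\mathcal F')\le\varepsilon+(b_1+2\varepsilon+2u|T|)\log|\Lambda_0| .$$
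For the original factors, Step 2 adds at most $\varepsilon$ to the right side. Let $u\to0$, and then $\varepsilon\to0$. $\square$

## 5. Cocycle and OE rigidity results

**5.1. Proof of the inequality in Theorem 0.1.** Fix $\varepsilon>0$, and take $S,E_0,\gamma_0$ from 4.1. Let $W\subset\Gamma$ be the set of endpoints of edges of $E_0$. By ergodicity, $W$ is almost surely non-empty.

Let $T_m\supset S$, $m\ge1$, be finite sets increasing to $\Gamma\setminus\{e\}$. Choose finite sets $\Lambda_m$ increasing to $\Lambda$, and let $\gamma_m$ be the partition recording which $s\in T_m$ satisfy $c(e,s)\in\Lambda_m$. By taking $\Lambda_m$ large enough, we arrange that $H(\gamma_m)<2^{-m}\varepsilon$.

Let $\mathcal F_0$ be the factor generated by $\gamma_0,\gamma_1,\dots$. By 3.2,
$$h(\sigma\mid\mathcal F_0)\ge h(\sigma)-2\varepsilon .$$

For $m\geq 1$, let $E_m$ be the set of edges $f\in\mathcal E_{T_m}$ with both endpoints in $W$ and with $c(f)\in\Lambda_m$. These sets are $\mathcal F_0$-measurable and increasing. Let $\mathcal F_m$ be generated by $\mathcal F_0$ and the values of $c$ on $E_m$. By 4.2,
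$$h(\sigma\mid\mathcal F_0)-h(\sigma\mid\mathcal F_m)\le b_1\log|\Lambda_m|\le b_1\log|\Lambda| .$$
If $b_1=0$, the middle term is zero for every $m$, however fast the sets $\Lambda_m$ grow. By 3.2.$2^\circ$, the factor $\mathcal F=\bigvee_m\mathcal F_m$ satisfies
$$h(\sigma)-h(\sigma\mid\mathcal F)\le b_1\log|\Lambda|+2\varepsilon .$$

It remains to see that $c$ descends to $\mathcal F$. Every pair of distinct points of $W$ is an edge of some $E_m$. So the restriction of $c$ to $W\times W$ is $\mathcal F$-measurable.

Fix an enumeration of $\Gamma$. For $a\in\Gamma$ let $p(a)=ag$, where $g$ is the first element with $ag\in W$. The map $p$ is equivariant and $\mathcal F$-measurable. Thus $c(p(a),p(b))$ is an $\mathcal F$-measurable cocycle. It equals $v_a^{-1}c(a,b)v_b$, where $v_a=c(a,p(a))$. $\square$

**5.2. Proof of sharpness in Theorem 0.1, and of Corollary 0.2.** Let $S$ be a finite generating set of $\Gamma$, and let $\Lambda\neq\{e\}$ be finite. Let $X$ be the quotient of $\Lambda^\Gamma$, with its Haar measure, by left multiplication by constants. The shift action $\sigma$ on $X$ is free and ergodic. It is generated by the values of $c(a,b)=y_a^{-1}y_b$ on $\mathcal E_S$.

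These values are independent and uniform on any forest. Their rank function $\rho$ therefore satisfies $\rho(f\mid A)=0$ if $A$ joins the endpoints of $f$, and $\rho(f\mid A)=\log|\Lambda|$ otherwise.

Let $\ell$ be a labeling with finitely many values. Let $G$ be the set of edges whose endpoints are not joined by edges with smaller labels. By induction on the label, $G$ connects $\Gamma$. So restriction to $G$ is injective on the space of $\ell^2$-cochains with zero sum around all closed paths. By 1.2 and 1.3,
$$\Phi(\rho,\ell)=\operatorname{dens}(G)\log|\Lambda|\ge(1+b_1)\log|\Lambda| .$$
For a general labeling with values in $(0,1)$, the pasts of $\lfloor2^m\ell\rfloor$ increase to those of $\ell$, so the same bound holds. Hence $h(\sigma)\ge(1+b_1)\log|\Lambda|$.

Now suppose that $v_a^{-1}c(a,b)v_b$ is $\mathcal F$-measurable. Then the partition $v:X\to\Lambda$ generates $X$ together with $\mathcal F$. By 3.1, $h(\sigma\mid\mathcal F)\le\log|\Lambda|$. Therefore $h(w)\ge b_1\log|\Lambda|$.

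This completes the proof of 0.1. Corollary 0.2 follows, using $\Lambda=\mathbb Z/2\mathbb Z$ when $b_1>0$. $\square$

**5.3. Proof of Theorem 0.3.** Non-amenability, the Haagerup property and the vanishing of $\beta_1^{(2)}$ are invariants of measure equivalence ([G], [Fu2]). So $\Lambda$ satisfies the same hypotheses as $\Gamma$.

Assume first that $\Lambda\curvearrowright^\theta Y$ has a finite generating partition $\beta$. By symmetry, it suffices to show that $t\,h(\sigma)\le h(\theta)$.

By (3.3 in [Fu1]) there is a free ergodic measure preserving action of $\Gamma\times\Lambda$ on a $\sigma$-finite space $(\Sigma,m)$ with the following properties. Each group has a fundamental domain of finite measure. The actions $\Gamma\curvearrowright\Sigma/\Lambda$ and $\Lambda\curvearrowright\Sigma/\Gamma$ are $\sigma$ and $\theta$. Finally, $m(\Sigma/\Lambda)=t\,m(\Sigma/\Gamma)$.

A fundamental domain for $\Lambda$ identifies $\Sigma$ with $X\times\Lambda$, on which $\Gamma$ acts through a $\Lambda$-valued cocycle $w$. Changing the domain replaces $w$ by an arbitrary cohomologous cocycle.

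Fix $\varepsilon>0$. By 0.1, we may assume that $w$ is measurable with respect to a factor $\mathcal F$ with $h(\sigma\mid\mathcal F)>h(\sigma)-\varepsilon$. By (1.1.2) and 3.2.$3^\circ$, we may also assume that $\Gamma$ acts freely on $X_0=X_{\mathcal F}$.

Then $\Gamma\times\Lambda$ acts freely and ergodically on $\Sigma_0=X_0\times\Lambda$. The quotient map $\pi:\Sigma\to\Sigma_0$ is equivariant and measure preserving, and its fibers carry equivariant probability measures. We view $X_0$ as a fundamental domain for $\Lambda$ in $\Sigma_0$.

*A common factor.* Integrate the indicator of a fundamental domain for $\Gamma$ over the fibers of $\pi$. This gives a function $\psi\ge0$ on $\Sigma_0$ whose sum over almost every $\Gamma$-orbit is $1$. On each such orbit, $\psi$ attains its maximum at finitely many points. Choosing one of them measurably gives a fundamental domain $Y_0$ for $\Gamma$ in $\Sigma_0$.

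Then $\pi^{-1}(Y_0)$ is a fundamental domain for $\Gamma$ in $\Sigma$, which we identify with $Y$. In particular $m(X_0)=t\,m(Y_0)$, and $\Sigma_0/\Gamma$ defines a factor $\mathcal G$ of $\theta$.

*Transport of the partition.* By ergodicity, we can split $Y_0$ into finitely many sets $Y_0^j$, $j\in J$, with injections $\chi_j:Y_0^j\to X_0$ given piecewise by elements of $\Gamma\times\Lambda$. Lift the maps $\chi_j$ to $\Sigma$, using the same group elements.

View $\beta$ as a $\Gamma$-invariant function on $\Sigma$. Define a partition $Z^j$ of $X$ to be $\beta\circ\chi_j^{-1}$ on the range of $\chi_j$, and blank elsewhere.

Fix $\omega\in X_0$. The points of $Y_0$ in the $\Gamma\times\Lambda$-orbit of $\omega$ are in bijection with $\Lambda$. Through the maps $\chi_j$, they are also in bijection with the non-blank indices in $\Gamma\times J$. So on the fiber $\pi^{-1}(\omega)$, the non-blank variables $Z_i$ are exactly the functions $\beta\circ\lambda$, $\lambda\in\Lambda$, each occurring once.

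These functions separate the points of the fiber, up to a null set, because $\beta$ generates $Y$ and $\Gamma$ acts freely on $\Sigma_0$. Hence $Z$ generates $X$ together with $\mathcal F$.

*Transport of the order.* Let $\ell$ be a labeling of $\Lambda$, given by a function on a $\Lambda$-space $\Xi$ independent of $Y$. Let $\Gamma$ act trivially on $\Xi$. Then $(\Sigma_0\times\Xi)/\Lambda\simeq X_0\times\Xi$ is an extension of the $\Gamma$-space $X_0$.

Lift the maps $\chi_j$ to $\Sigma_0\times\Xi$, and transport $\ell$ as we transported $\beta$. Give the blank indices any constant label. This defines a labeling $\tilde\ell$ of $\Gamma\times J$ over $X_0\times\Xi$.

The bijection above respects variables and labels, and the fiber measures are equivariant. So for $y\in Y_0^j\times\Xi$, the entropy of $Z^j$ given its past at $\chi_j(y)$ equals the entropy of $\beta$ given its past at $y$. The maps $\chi_j$ preserve the measure, and blank variables contribute nothing. Integrating and summing over $j$ gives
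$$m(X_0)\,\Phi(\rho_{Z|\mathcal F},\tilde\ell)=m(Y_0)\,\Phi(\rho_{\beta|\mathcal G},\ell).$$

Take the infimum over $\ell$, and use 3.1 and (3.0.1). We obtain
$$t\,(h(\sigma)-\varepsilon)\le t\,h(\sigma\mid\mathcal F)\le h(\theta\mid\mathcal G)\le h(\theta).$$
Since $\varepsilon$ is arbitrary, this proves the equality in 0.3.

Finally, let $\theta$ be arbitrary. If $h^{\rm Rok}(\theta)=\infty$, there is nothing to prove. Otherwise, (1.1.1) provides finite generating partitions, and 3.2.$1^\circ$ gives $h^{\rm Rok}(\theta)\ge h(\theta)=t\,h(\sigma)$. $\square$

**5.4. Proof of Corollary 0.4.** For $1^\circ$, suppose that $\mathcal R_\sigma\simeq\mathcal R_\sigma^t$. Since $\Gamma$ is finitely generated, $b_1<\infty$. If $b_1>0$, then $t=1$ by Gaboriau's scaling formula ([G]). If $b_1=0$, then 0.3 gives $h(\sigma)=t\,h(\sigma)$. As $0<h(\sigma)<\infty$, again $t=1$.

The groups in $2^\circ$ are non-amenable Haagerup groups with $b_1=0$. By (1.1 in [PV]), for any of their free ergodic actions, $L^\infty X$ is the only Cartan subalgebra of $L^\infty X\rtimes\Gamma$ up to unitary conjugacy. So the isomorphism of factors gives $\mathcal R_\sigma\simeq\mathcal R_\theta^t$ ([FM]), and 0.3 applies. $\square$

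## 6. Final remarks

**6.1.** Neither non-amenability nor the condition $b_1=0$ can be dropped from 0.3, by [OW] and [B2] respectively. The essential use of non-amenability is in 4.1. For an amenable group, the edges on which a cocycle takes its values in a given finite set may form only finite components.

**6.2.** The equality $h(w)=0$ does not imply that $w$ untwists. Suppose that the cocycle in 5.2 satisfied $v_a^{-1}c(a,b)v_b=\delta(a^{-1}b)$ for a group morphism $\delta$. Then the function $\psi=y_ev$ on $\Lambda^\Gamma$ would satisfy $\psi_a=\psi\,\delta(a)$ for all $a$. By weak mixing it would be constant, which is impossible since $y_e$ is not a function on $X$. So for general actions, the conclusion of 0.1 cannot be improved to descent to the trivial factor, even when $b_1=0$.

**6.3.** The Haagerup property is used only to make the sets $N_i$ finite. This gives the cancellation in 2.3 and the finite supports in Step 5 of 4.2. Lemma 2.2 holds for any normalized real positive definite function. It would be interesting to find an argument which treats the remaining directions by Popa's deformation/rigidity method, and so covers all groups.

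**6.4.** We have $h(\sigma)\le h^{\rm Rok}(\sigma)$, with equality for Bernoulli actions with finite base. We do not claim equality in general. In particular, 0.3 does not assert that Rokhlin entropy itself is an OE invariant.
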